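\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Wave propagators under a lower Ricci bound]
{Sharp global $L^p$-boundedness of wave propagators
under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $L^p$ estimates of Miyachi, Peral and Seeger--Sogge--Stein
for the wave equation hold on every complete Riemannian manifold with Ricci
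curvature bounded below and positive injectivity radius. The estimates are
global in space and hold on a uniform time interval. They include the critical
order $(n-1)|1/p-1/2|$ for all $1<p<\infty$ and the Hardy space endpoint.
No upper curvature bound is assumed, and the metric need not be bounded in any
H\"older class $C^{1,\gamma}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $(M,g)$ be a complete smooth Riemannian manifold of dimension $n\geq2$,
let $P=\sqrt{-\Delta}$, and let
\[
u(t)=\cos(tP)u_0+\frac{\sin(tP)}{P}u_1
\]
be the solution of the wave equation with data $(u_0,u_1)$. These two
propagators are the basic examples of Fourier integral operators. We ask which
assumptions on $M$ guarantee the global estimate
\begin{equation}\label{est}
\|u(t)\|_{L^p}\leq C\big(\|(1-\Delta)^{s_p/2}u_0\|_{L^p}
+\|(1-\Delta)^{(s_p-1)/2}u_1\|_{L^p}\big),
\end{equation}
where $s_p=(n-1)|1/p-1/2|$. For $1<p<\infty$ the following is known:
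\begin{itemize}
\item \eqref{est} holds on $\R^n$, and $s_p$ cannot be lowered for $t\neq0$
(Miyachi \cite{Mi}, Peral \cite{Pe});
\item it holds on compact manifolds, by the local theory of Fourier integral
operators (Seeger, Sogge and Stein \cite{SSS});
\item local bounds for such operators on $\R^n$ become global under uniform
assumptions on the phase and amplitude (Ruzhansky and Sugimoto \cite{RS});
\item \eqref{est} holds if the injectivity radius is positive and the curvature
is bounded with all its derivatives (see \cite{LRSY}).
\end{itemize}

The local-to-global argument of \cite{RS} shows that the central issue is the
uniformity of the local estimate. Fourier integral parametrices give uniformity
only when many derivatives of $g$ are under control. For rough coefficients
there is the following result of Hassell and Rozendaal:

\begin{thm}[\cite{HR}]\label{Th:HR}
Let $a_{ij}$ be real, bounded and uniformly elliptic on $\R^n$, and of class
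$C^\gamma$ with $\gamma\geq2$, where $C^2$ is read as $C^{1,1}$. If
$1<p<\infty$ and $s_p<\gamma-1$, then solutions of
$\partial_t^2u=\partial_i(a_{ij}\partial_ju)$ satisfy \eqref{est}, with
Euclidean Sobolev norms, for every $t$.
\end{thm}

The endpoint $p=1$ was obtained by Liu, Rozendaal and Song \cite{LRS} for
$\gamma>(n+1)/2$. Frey and Portal \cite{FP} treated Lipschitz coefficients with
a special structure, and Chen and Smith \cite{CS} proved dispersive estimates
under two-sided bounds on the sectional curvature.

The elliptic and parabolic $L^p$ theory on manifolds, on the other hand, is
commonly developed under the much weaker assumptions
\begin{equation}\label{geom}
\Ric\geq-Kg,\qquad \inj(M)\geq\iota>0
\end{equation}
(see e.g. \cite{MV}). In this setting, finite propagation speed, used as in
\cite{CGT}, gives \eqref{est} with $s_p$ replaced by any $s>n|1/p-1/2|$.
We show that the sharp order holds:

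\begin{thm}\label{main}
There exists $t_0=t_0(n,K,\iota)>0$ with the following property. Assume
\eqref{geom}, and let $|t|\leq t_0$ and $1<p<\infty$. Then \eqref{est} holds
with $C=C(n,K,\iota,p)$. It also holds for $p=1$ if the norms on the right are
those of the local Hardy space $h^1(M)$.
\end{thm}

The metrics satisfying \eqref{geom} can be far rougher than those of Theorem
\ref{Th:HR}. For example, take a flat two-dimensional cone with a small angle
defect $\delta$, and round off its vertex at scale $\delta$. The curvature is
non-negative and has size $\delta^{-1}$ near the vertex. Its integrals along
geodesics are bounded, and by Gauss--Bonnet there are no geodesic loops, so
\eqref{geom} holds uniformly in $\delta$. A uniform $C^{1,\gamma}$ bound would
force the total curvature of the cap to be $O(\delta^{1+\gamma})$, which is
false.

Theorem \ref{main} comes from the fact that a pulse of width $h$ stays close to
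the light cone:

\begin{thm}\label{Th:cone}
Assume \eqref{geom}, and let $\alpha=33/64$. Let $0<h\leq1$, $|t|\leq t_0$ and
$o\in M$. Then for $f$ supported in $B(o,h)$ and smooth $\psi$ supported in
$[1/2,2]$,
\begin{equation}\label{cone}
\Big\|\Big(1+\frac{|\dist(\cdot,o)-|t||}{h}\Big)^{\alpha}
\psi(hP)e^{itP}f\Big\|_{L^2}\leq C\|\psi\|_{C^3}\|f\|_{L^2},
\end{equation}
where $C=C(n,K,\iota)$.
\end{thm}

Only the inequality $\alpha>1/2$ matters, as we show in Section \ref{S2}.
Section \ref{S3} collects the properties of distance functions that follow from
\eqref{geom}, and Theorem \ref{Th:cone} is proved in Section \ref{S4}.

The proof uses no parametrix. We pass to the Schr\"odinger equation, remove the
exact phase given by $\dist(\cdot,o)^2$, and take the Fourier transform in a
mass parameter. The dual variable $\sigma$ measures the delay behind the light
cone, and high frequencies of the amplitude move quickly in $\sigma$. They
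therefore interact only briefly with the main part of the wave. This gain by
itself corresponds to $\alpha=1/2$. To go beyond it we use that the Laplacian
of $\dist(\cdot,o)^2$ has bounded variation along rays, which is where the sign
in the Ricci bound enters.

The Hessian of the phase is controlled only in $BMO$. We deal with this by a
weight in the spirit of Alinhac's ghost weight \cite{Al}, and by a regularity
exponent which decreases in time, as in Bahouri and Chemin \cite{BC}. This
device and the use of a single-valued phase restrict us to $|t|\leq t_0$. We do
not know whether \eqref{geom} implies \eqref{est} for all $t$.

\section{A local-to-global argument}\label{S2}

We use the following consequence of the harmonic radius estimate of Anderson
and Cheeger:

\begin{thm}[\cite{AC}]\label{Th:AC}
Assume \eqref{geom}. After multiplying $g$ by a constant depending only on
$n,K,\iota$, we have $\Ric\geq-g$ and $\inj(M)\geq5$, and every ball $B(o,5)$
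carries harmonic coordinates $x$ centred at $o$ with
\[
g_{ij}(0)=\delta_{ij},\qquad \tfrac12\leq(g_{ij})\leq2,\qquad
\|g_{ij}\|_{C^{1/2}}\leq C(n).
\]
\end{thm}

From now on $g$ is normalised in this way, and constants implied by $\lesssim$
depend only on $n$, on the exponents, and on fixed cut-off functions. The
normalisation does not affect \eqref{est}. Indeed, for $A\geq1$ every real
power of
\begin{equation}\label{binom}
(1-\Delta)(A^2-\Delta)^{-1}=1-(A^2-1)(A^2-\Delta)^{-1}
\end{equation}
is bounded on $L^p$, $1\leq p\leq\infty$, by the binomial series.

In harmonic coordinates $\Delta=g^{ij}\partial_i\partial_j$. Interior $W^{2,p}$
estimates and Sobolev embedding on balls of radius $h\leq1$ give
\begin{equation}\label{sup}
\|(1-h^2\Delta)^{-n}f\|_{L^\infty}+h\|\nabla(1-h^2\Delta)^{-n}f\|_{L^\infty}
\lesssim h^{-n/2}\|f\|_{L^2}.
\end{equation}
We also recall from \cite{CGT} that the kernel of $F(P)$ is supported in
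$\dist(x,y)\leq s$ if $F$ is even and $\supp\widehat F\subset[-s,s]$.

\begin{defn}
An \emph{atom} centred at $y$ is a function $a$ supported in a ball $B(y,r)$,
$r\leq1$, such that $\|a\|_{L^2}\leq r^{-n/2}$, and $\int a=0$ if $r<1$. The
space $h^1(M)$ consists of the $\ell^1$-combinations of atoms, with the
quotient norm.
\end{defn}

The result of this section is the following criterion:

\begin{thm}\label{Th:crit}
Suppose that \eqref{cone} holds with some $\alpha>1/2$ and $t_0\leq1$. Then the
conclusions of Theorem \ref{main} hold.
\end{thm}

We begin with the local estimate, which follows the scheme of \cite{SSS}.

\begin{lem}\label{Lem:atom}
Let $\psi_j$ be supported in $[1/2,2]$ with $\|\psi_j\|_{C^3}\leq1$, let
$|t|\leq t_0$, and set
\[
S_z=\sum_{j=1}^J2^{-jz}\psi_j(2^{-j}P)e^{itP}.
\]
If $\re z=(n-1)/2$, then $\|S_za\|_{L^1(B(y,4))}\lesssim1$ for every atom $a$
centred at $y$.
\end{lem}

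\begin{proof}
Put $H(x,y)=|\dist(x,y)-|t||$ and $h=2^{-j}$. By Bishop's inequality the set of
$x\in B(y,5)$ with $H(x,y)\leq\delta$ has volume $O(\delta)$. So \eqref{cone}
and the Cauchy--Schwarz inequality give, for $\supp f\subset B(y,h)$ and
$\delta\geq0$,
\begin{equation}\label{L1}
\|\psi(hP)e^{itP}f\|_{L^1(B(y,5)\cap\{H(\cdot,y)\geq\delta\})}
\lesssim h^{1/2}(1+\delta/h)^{1/2-\alpha}\|\psi\|_{C^3}\|f\|_{L^2}.
\end{equation}
Let $\eta$ be an even Schwartz function without zeros in $[-2,2]$ and with
$\supp\widehat\eta\subset(-1/2,1/2)$. We write
$\psi_j(hP)=(\psi_j/\eta)(hP)\eta(hP)$. The kernel $\eta_h(\cdot,y')$ of
$\eta(hP)$ is supported in $B(y',h/2)$, and \eqref{sup} gives
\[
\|\eta_h(\cdot,y')\|_{L^2}\lesssim h^{-n/2},\qquad
\|\eta_h(\cdot,y')-\eta_h(\cdot,y)\|_{L^2}\lesssim h^{-1-n/2}\dist(y,y').
\]

If $h\geq2r$, then $\eta(hP)a$ is supported in $B(y,h)$ and has $L^2$ norm
$O(rh^{-1-n/2})$. By \eqref{L1} the $j$-th term of $S_za$ contributes $O(r/h)$.

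If $h<2r$, we apply \eqref{L1} with $\delta=r$ to each $\eta_h(\cdot,y')$,
$y'\in B(y,r)$. On $\{H(\cdot,y)\geq2r\}$ the $j$-th term then contributes
$O((h/r)^{\alpha-1/2})$. The complement has volume $O(r)$, and there the
contribution is $O(r^{1/2}h^{(n-1)/2}r^{-n/2})$. All three bounds have bounded
sums over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:crit}]
By duality we may take $1\leq p\leq2$. Put $s=s_p$ and $A=2n$. In view of
\eqref{binom} and
\[
\frac{\sin t\xi}{\xi}=\frac{\xi\sin t\xi}{A^2+\xi^2}
+\frac{A^2}{A^2+\xi^2}\int_0^t\cos(t'\xi)\,dt',
\]
it suffices to treat $F(P)$, where $F(\xi)=e^{it\xi}m(\xi)+e^{-it\xi}m(-\xi)$
and $m(\xi)$ is $(A^2+\xi^2)^{-s/2}$ or $\xi(A^2+\xi^2)^{-(s+1)/2}$.

Write $m=m_0+m_1$, where $m_0$ is a symbol of order $-s$ with
$\supp\widehat m_0\subset[-1,1]$, and $\widehat m_1$ is smooth with all
derivatives $O(e^{-A|\cdot|/2})$. Accordingly $F=F_0+F_1$. Cut $\widehat F_1$
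into even pieces supported near $\pm l$, $l=0,1,\dots$. By \eqref{sup}, the
kernel of the $l$-th piece has $L^2$ norm $O(e^{-nl})$ in either variable, and
it is supported in a ball of volume $O(e^{nl})$. Hence $F_1(P)$ is bounded on
every $L^p$.

The operator $F_0(P)$ enlarges supports by at most $2$. It is the sum of a low
frequency term, which maps $L^p$ to $L^2$ by \eqref{sup}, and two strong limits
as $J\to\infty$ of multiples of operators $S_s$. Lemma \ref{Lem:atom} therefore
gives a uniform bound on atoms. This settles $p=1$, because our operators are
continuous from $L^1$ to distributions.

Let $1<p\leq2$, and let $\chi$ be a cut-off in the harmonic chart at $o$,
supported in $B(o,1/2)$ and equal to $1$ on $B(o,1/10)$. The map
$\varphi\mapsto(\det g)^{-1/2}\chi\varphi$ sends $H^1(\R^n)$ to
$\ell^1$-combinations of atoms centred in $B(o,1)$ (see \cite{Go}). Also $S_z$
is bounded on $L^2$ when $\re z=0$. Complex interpolation \cite{FS} now bounds
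$F_0(P)$ from $L^p(B(o,1/10))$ to $L^p(B(o,3))$, uniformly in $o$. Finally we
let $o$ run through a maximal $1/10$-separated set. The balls $B(o,3)$ have
bounded overlap, so the local estimates add up to the global one.
\end{proof}

\section{Distance functions}\label{S3}

Fix $o\in M$ and set
\[
r=\dist(\cdot,o),\qquad U=\nabla^2(r^2/2)-I,\qquad q=\tr U.
\]
We regard $U$ as an endomorphism, so that it is unchanged when $g$ is
multiplied by a constant. The first lemma is essentially known (see \cite{AC}
and Dai and Wei \cite{DW}).

\begin{lem}\label{Lem:ray}
There is $r_1=r_1(n)>0$ such that along every unit speed geodesic $\gamma$ from
$o$, and for $r\leq r_1$,
\begin{equation}\label{ray}
|q(r)|+\int_0^r|q'(s)|\,ds+\int_0^r|U(s)|^2\,\frac{ds}{s}\lesssim r.
\end{equation}
Moreover, $g_{ij}=\delta_{ij}+O(r^{1/2})$ in normal coordinates at $o$.
\end{lem}

\begin{proof}
Let $r_-$ and $r_+$ be the distances from $\gamma(-1)$ and $\gamma(2)$. Their
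sum attains its minimum on $\gamma([0,1])$, so $\Delta r_-\geq-\Delta r_+$
there. Laplacian comparison then gives $|\Delta r_-|\lesssim1$ on this segment.
Let $S$ be the Hessian of $r_-$ on $\dot\gamma^\perp$, in a parallel frame, and
let $\kappa=\Ric(\dot\gamma,\dot\gamma)\geq-1$. Integrating the traced Riccati
equation $(\tr S)'+|S|^2+\kappa=0$, we get
\[
\int_0^1(|S|^2+|\kappa|)\,ds\lesssim1.
\]

Let $N$ solve $N'=I+SN+NS$, $N(0)=0$. Gronwall's inequality gives
$|N-rI|\lesssim r\int_0^r|S|\lesssim r^{3/2}$, so $N$ is invertible on
$(0,r_1]$. The matrix $A=S+N^{-1}-r^{-1}I$ satisfies
$|A|\lesssim|S|+r^{-1}\int_0^r|S|$. By Hardy's inequality,
$\int_0^{r_1}|A|^2\lesssim1$.

Now $S+N^{-1}$ solves the same Riccati equation as $S$, and the Jacobi fields
with $J'=(r^{-1}I+A)J$ vanish at $0$. Hence $r^{-1}I+A$ is the Hessian of $r$.
Thus $U=rA$ on $\dot\gamma^\perp$, while $U\dot\gamma=0$. The estimate
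\eqref{ray} follows from
\[
(r^2\tr A)'=-r^2(|A|^2+\kappa),\qquad q'=-\tr A-r(|A|^2+\kappa).
\]
The last assertion follows from $\int_0^r|A|\lesssim r^{1/2}$.
\end{proof}

For small $t>0$ we consider the metric $t^{-2}g$ in the harmonic coordinates
$y=x/t$. Its coefficients are $G_{ij}(y)=g_{ij}(ty)$, and $G-I=O(t^{1/2})$ in
$C^{1/2}$ on any fixed ball. We write
\[
\|f\|_*=\|f\|_{L^2(\R^n)}+\|f\|_{BMO(\R^n)}.
\]
This norm controls the $L^m$ norms for $2\leq m<\infty$. Riesz transforms are
bounded for it, and so is multiplication by $C^{1/2}$ functions supported in a
fixed ball.

\begin{lem}\label{Lem:bmo}
For fixed $\chi\in C_0^\infty(\{|y|<300\})$ and small $t$,
\[
\|\chi\,\partial G\|_*+\|\chi U\|_*\lesssim t^{1/2}.
\]
\end{lem}

\begin{proof}
Write $f=O_*$ if $\|\chi f\|_*\lesssim t^{1/2}$ for every such $\chi$. For $y'$
in a fixed ball, let $\phi=\dist_G(\cdot,y')^2/2$ and $v=\phi-|y-y'|^2/2$. By
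Lemma \ref{Lem:ray} at the point $y'$, both $v$ and
$G^{ij}\partial_i\partial_jv$ are $O(t^{1/2})$ on fixed balls. Interior
estimates give $v=O(t^{1/2})$ in $C^{1,1/2}$. With $\Delta_0$ the Euclidean
Laplacian, we obtain
\[
\|\partial^2(\chi v)\|_*\lesssim\|\Delta_0(\chi v)\|_*
\lesssim t^{1/2}+t^{1/2}\|\partial^2(\chi v)\|_*.
\]
Hence $\partial^2\phi-I=O_*$. Differentiating
$G^{ij}\partial_i\phi\,\partial_j\phi=2\phi$ gives
\[
(\partial_lG^{ij})\,\partial_i\phi\,\partial_j\phi
=2(\delta_{lj}-G^{ij}\partial_i\partial_l\phi)\,\partial_j\phi=O_*.
\]
Take $y'=A(e_i+e_j)$, $i\leq j$, with a large constant $A$. At each $|y|<300$
the corresponding tensors $\partial\phi\otimes\partial\phi$ form a basis of the
symmetric matrices, and the dual basis is bounded in $C^{1/2}$. So
$\partial G=O_*$. Taking $y'=0$ now gives $U=O_*$.
\end{proof}

We also need the following inequality for $L=-G^{ij}\partial_i\partial_j$. If
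$\rho\geq0$ is Lipschitz with compact support in $\{|y|<300\}$, then
\begin{equation}\label{CZ}
\|\rho\,\partial^2v\|_{L^2}\lesssim\|\rho Lv\|_{L^2}
+\big\||\partial\rho|\,\partial v\big\|_{L^2}.
\end{equation}
Indeed, integration by parts bounds
$\int\rho^2(|\partial^2v|^2-|\Delta_0v|^2)$ by
$C\int\rho|\partial\rho||\partial v||\partial^2v|$, and
$|Lv+\Delta_0v|\lesssim t^{1/2}|\partial^2v|$.

\section{Wave propagators}\label{S4}

We deduce Theorem \ref{Th:cone} from a statement about the Schr\"odinger
equation. Fix $\psi_0\in C_0^\infty((1/4,3))$ equal to $1$ on $[1/2,2]$, and
$\zeta\in C_0^\infty((1/4,9))$ equal to $1$ on $[1/3,8]$. For $f$ supported in
$B(o,h)$ with $\|f\|_{L^2}=1$, set
\[
u(t,\nu)=e^{i\nu th\Delta/2}\psi_0(hP)f.
\]

\begin{thm}\label{Th:amp}
If $t_0=t_0(n)$ is small enough and $h\leq t_0/2$, then
\[
a_0(\nu,x)=\zeta(\nu)e^{-ir^2/(2\nu t_0h)}u(t_0,\nu,x)
\]
is bounded in $H^{33/64}(\R_\nu;L^2(B(o,2t_0)))$ by a constant depending only
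on $n$.
\end{thm}

The deduction uses a weighted form of finite propagation speed.

\begin{lem}\label{Lem:speed}
Let $w\geq0$ be $1$-Lipschitz on $M$, let $0\leq\alpha\leq1$, and let
$\supp\psi\subset[1/2,2]$. Then for all $t\in\R$ and $h>0$,
\[
\|(1+(w-|t|)_+/h)^\alpha\psi(hP)e^{itP}v\|_{L^2}
\lesssim\|\psi\|_{C^3}\|(1+w/h)^\alpha v\|_{L^2}.
\]
\end{lem}

\begin{proof}
Let $w_1$ and $w_2$ be the weights on the left and right, and put
$A_s=1+|s-|t||/h$. The operator equals $\int_0^\infty\kappa(s)\cos(sP)\,ds$
with $|\kappa(s)|\lesssim\|\psi\|_{C^3}h^{-1}A_s^{-3}$. If $\dist(x,x')\leq s$,
then $w_1(x)\leq A_sw_2(x')$. Hence
\[
\int_{w_1>l}|\cos(sP)v|^2\leq\int_{A_sw_2>l}|v|^2.
\]
Integration against $2l\,dl$ gives
$\|w_1\cos(sP)v\|_{L^2}\leq A_s\|w_2v\|_{L^2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:cone}, assuming Theorem \ref{Th:amp}]
By complex conjugation it is enough to consider $e^{-itP}$ with
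$0\leq t\leq t_0$. Lemma \ref{Lem:speed} with $w=r$ takes care of the region
$r\geq t$, and of all $h$ bounded away from $0$. For small $h$ and
$s\in[t_0,2t_0]$, consider the subordination integral
\[
v(s)=h^{-1/2}\int e^{-is^2/(2\nu t_0h)}\zeta(\nu)u(t_0,\nu)\,d\nu
=h^{-1/2}\int e^{-i\kappa/\nu}a_0(\nu,x)\,d\nu,
\]
where $\kappa=(s^2-r^2)/(2t_0h)$.

At the spectral value $hP=\xi$, the phase of the first integral has one
non-degenerate critical point $\nu=s/(t_0\xi)$, with critical value $-s\xi/h$.
Stationary phase gives $v(s)=m_s(hP)e^{-isP}f$, where $m_s$ is bounded in
$C_0^\infty((1/4,3))$ and $|m_s|\gtrsim1$ on $[1/2,2]$.

In the second integral we use $1/\nu$ as the variable and apply Plancherel's
theorem in $\kappa$. Since $d\kappa=s\,ds/(t_0h)$ and
$|\kappa|\geq|s-r|/(2h)$, Theorem \ref{Th:amp} yields
\[
\int_{t_0}^{2t_0}\|(1+(s-r)_+/h)^\alpha v(s)\|_{L^2}^2\,ds\lesssim1.
\]
Choose $s$ for which the integrand is $O(1)$, and write
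\[
\psi(hP)e^{-itP}f=(\psi/m_s)(hP)e^{i(s-t)P}v(s).
\]
Lemma \ref{Lem:speed} with $w=(s-r)_+$ gives \eqref{cone} in the region
$r\leq t$.
\end{proof}

The rest of the paper is devoted to Theorem \ref{Th:amp}. We put
\[
\tau=\log t,\qquad\hbar=h/t,\qquad\Omega_j=B(o,30jt)\qquad(h\leq t\leq t_0).
\]
From here on, $\nabla$, the volume, the $L^2(M)$ norm $\|\cdot\|$, and the
non-negative Laplacian $L=-t^2\Delta$ all refer to the metric $t^{-2}g$.

Let $V=\chi_1(r/t)\,r\partial_r$, where the cut-off equals $1$ on $\Omega_6$
and vanishes outside $\Omega_7$, and set $D=\partial_\tau+V$. We redefine
$U=\nabla V-I$ and $q=\tr U$, which changes nothing on $\Omega_6$. Then $q$ is
bounded, and $U$ is bounded in $L^\infty(M\setminus\Omega_7)$ and in
$L^m(\Omega_7)$ for each $m<\infty$. Along $D$ the metric changes at the rate
$2U$ and the volume at the rate $q$. Differentiating
$\int\nabla v_1\cdot\nabla v_2=\int v_2Lv_1$ along $D$, we find
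\begin{equation}\label{comm}
[D,L]=\nabla^*(q-2U)\nabla-qL.
\end{equation}

Besides the harmonic coordinates $y$ we use the coordinates
$z=t^{-1}\exp_o^{-1}x$ on $\Omega_6$. In them $D=\partial_\tau$, and the metric
is $I+O(t^{1/2})$. At fixed $z$, \eqref{ray} reads
\begin{equation}\label{ray2}
|q|+\int_{-\infty}^\tau(|Dq|+|U|^2)\,d\tau'\lesssim t.
\end{equation}

Let $\chi(y)$ be a fixed cut-off, equal to $1$ on $\Omega_2$ and supported in
$\Omega_3$. Let $\theta$ be smooth, with $\theta=0$ on $(0,1]$ and $\theta=1$
on $[2,\infty)$. Define the amplitude
\[
a=t^{n/2}\zeta(\nu)\,\theta(t/h)\,\chi\,e^{-ir^2/(2\nu th)}u,
\]
extended by zero to $t<h$. The phase solves the Hamilton--Jacobi equation, so
\begin{gather*}
Da+\tfrac12qa+\tfrac i2\nu\hbar La=F,\\
F=t^{n/2}\zeta e^{-ir^2/(2\nu th)}
[\partial_\tau+\tfrac i2\nu\hbar L,\theta\chi]u.
\end{gather*}
We apply the unitary Fourier transform with kernel $e^{i\nu\sigma}$ and keep
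the same letters. The equation becomes
\begin{equation}\label{eq}
Da+\tfrac12qa+\tfrac12\hbar L\partial_\sigma a=F,
\end{equation}
and we have
\begin{equation}\label{F}
\int\|a\|^2d\sigma\lesssim1,\qquad
\int\jp\sigma^4(\|F\|^2+\|\nabla F\|^2)\,d\sigma\lesssim\hbar^2.
\end{equation}

To verify the second bound, write $u=\int_0^\infty\kappa(s)\cos(sP)f\,ds$.
Non-stationary phase gives $\kappa(s)=O(h^{-1}(s/h)^{-m})$ for $s\geq28t$ and
every $m$. Thus $t^{n/2}u$ is $O(\hbar^\infty)$ in
$L^2(M\setminus\Omega_1)$. The same argument applies to
$t^{n/2}L^j\partial_\nu^lu$, and for $t\leq2h$ these functions are $O(1)$ in
$L^2(M)$. For $t\geq2h$, $F$ is supported in $\Omega_3\setminus\Omega_2$. The
bound now follows from \eqref{CZ}, Sobolev embedding, and the $L^m$ bounds for
$\partial G$.

On functions with $\nu$-support in $\supp\zeta$, the operators
$\partial_\sigma$ and $\partial_\sigma^{-1}$ are convolutions with Schwartz
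functions. They are therefore bounded on $L^2(w\,d\sigma)$ whenever
$w(\sigma)\lesssim\jp{\sigma-\sigma'}w(\sigma')$.

For $k=1,2,4,\dots$ we introduce
\[
R=(1+k^{-2}L)^{-1},\qquad\omega=\hbar k^2,\qquad\lambda=2+\omega,\qquad
X=1+\omega/\jp\sigma,
\]
suppressing the index $k$. Note that $\partial_\tau\omega=-\omega$ and
$X\leq\lambda$. We also define $B=B(\tau,\sigma)\geq0$ by
\[
B^2=\jp\sigma\|a\|^2+\hbar\|\nabla a\|^2
+\hbar\|\nabla\partial_\sigma a\|^2+\|F\|^2.
\]
The spectral theorem gives
\begin{equation}\label{half}
k^{-1}\|\nabla Ra\|\leq\|(1-R)^{1/2}a\|\lesssim\lambda^{-1/2}B.
\end{equation}

Let $\chi_2(y)$ equal $1$ on $\Omega_4$ and be supported in $\Omega_5$. Define
the matrix $\mathsf U$ by
\[
\nabla^*\chi_2(q-2U)\nabla=-(\det G)^{-1/2}\partial_i\mathsf U^{ij}\partial_j.
\]
By Lemma \ref{Lem:bmo}, $\|\mathsf U\|_*\lesssim t^{1/2}$. Let
$\mathsf U_\delta$ be its mollification in $y$ at scale $\delta$, and put
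$\rho=|\mathsf U_{1/k}|$. Then
$|\partial\rho|\leq|\partial\mathsf U_{1/k}|\lesssim t^{1/2}k$.

The next lemma shows that the possibly large factor $\rho$ multiplies only the
high frequencies.

\begin{lem}\label{Lem:comm}
If $\supp\varphi\subset\Omega_3$, then
\begin{align}
\|[D,R]\varphi\|&\lesssim\|\rho(1-R)\varphi\|
+t^{1/2}\|(1-R)^{1/2}\varphi\|+k^{-2}\|\varphi\|,\label{DR}\\
\|\rho R\varphi\|&\lesssim\|\rho\varphi\|+t^{1/2}\|\varphi\|.\label{rhoR}
\end{align}
\end{lem}

\begin{proof}
Put $v=R\varphi$, so that $k^{-2}Lv=(1-R)\varphi$ and
$[D,R]\varphi=-k^{-2}R[D,L]v$. We use \eqref{comm} and $\|R\nabla^*\|\leq k$.

By the Davies--Gaffney estimate for $R$, both $v$ and $\nabla v$ are
$O(k^{-\infty}\|\varphi\|)$ in $L^2$ at distance at least $1$ from $\Omega_3$.
There $Lv=-k^2v$, so \eqref{CZ} gives the same bound for $\partial^2v$ on
$\Omega_7\setminus\Omega_4$. By Sobolev embedding, the term containing
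$(1-\chi_2)(q-2U)$ contributes $O(k^{-2}\|\varphi\|)$. The term containing $qL$
contributes $O(t\|(1-R)\varphi\|+k^{-2}\|\varphi\|)$.

In the remaining term we split
$\mathsf U=(\mathsf U-\mathsf U_{1/k})+\mathsf U_{1/k}$. The John--Nirenberg,
H\"older and Sobolev inequalities on cubes of side $1/k$ give
\[
k^{-1}\|(\mathsf U-\mathsf U_{1/k})\partial v\|\lesssim
t^{1/2}\big(k^{-1}\|\nabla v\|+k^{-2}\|\partial^2v\|_{L^2(\Omega_6)}\big),
\]
and $\|\partial^2v\|_{L^2(\Omega_6)}\lesssim\|Lv\|+\|\nabla v\|$ by \eqref{CZ}.
Using \eqref{CZ} once more, now with the weight $\rho$,
\[
k^{-2}\|\partial_i(\mathsf U^{ij}_{1/k}\partial_jv)\|
\lesssim k^{-2}\|\rho Lv\|+t^{1/2}k^{-1}\|\nabla v\|.
\]
Both $k^{-1}\|\nabla v\|$ and $k^{-2}\|Lv\|$ are at most
$\|(1-R)^{1/2}\varphi\|$, so \eqref{DR} follows. Finally,
$[\rho,R]=k^{-2}R[L,\rho]R$ has norm
$O(k^{-1}\|\nabla\rho\|_{L^\infty})$, which gives \eqref{rhoR}.
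\end{proof}

Up to a logarithm, $\rho$ can be absorbed by a bounded weight.

\begin{lem}\label{Lem:weight}
There are functions $\Gamma\geq0$ and $W\approx1$ of $(\tau,x)$ such that
\[
\rho\lesssim\Gamma^{1/2}+t^{1/2}\log\lambda,\qquad
DW=-t^{-1/2}\Gamma W,\qquad|\nabla W|\lesssim t^{1/2}k/\lambda.
\]
Moreover, $\supp\Gamma\subset\Omega_6$, and $\int\Gamma\,d\tau\lesssim1$ at
each fixed $z$.
\end{lem}

\begin{proof}
Put $\ell=\lambda/k$. This length decreases in $\tau$, and changes by a bounded
factor on unit intervals. Fix $0\leq\eta\in C_0^\infty(\{|z|<5\})$ equal to $1$
for $|z|\leq4$. Let $\Gamma=0$ when $\ell>1$, and otherwise let
\[
\Gamma(\tau,z)=\ell^{-n}\int_{|z'|<150}
\eta\Big(\frac{z-z'}{\ell}\Big)|U(\tau,z')|^2\,dz'.
\]
If $\ell\leq1$, the $BMO$ bound gives
$|\mathsf U_{1/k}-\mathsf U_\ell|\lesssim t^{1/2}\log\lambda$, and
$|\mathsf U_\ell|^2\lesssim\Gamma$. If $\ell>1$, then
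$\rho\lesssim t^{1/2}(1+\log k)\lesssim t^{1/2}\log\lambda$.

By \eqref{ray2} and Fubini's theorem,
$\int_{\tau-1}^\tau(\Gamma+\ell|\nabla\Gamma|)\,d\tau'\lesssim t$ at fixed $z$.
Summing over unit intervals, we see that
\[
W=\exp\Big(-\int_{\log h}^\tau e^{-\tau'/2}\Gamma(\tau',z)\,d\tau'\Big)
\]
has the required properties.
\end{proof}

The term $qa$ in \eqref{eq} has no uniform regularity in space, but it has some
along rays. We write $\int^T$ for the integral over $\log h\leq\tau\leq T$,
where $T\leq\log t_0$, and set
\[
[\varphi]=\lambda^{-1/2}\|\varphi\|+\lambda^{-1}\|D\varphi\|
+\lambda^{-1}\|\Gamma^{1/2}\varphi\|.
\]

\begin{lem}\label{Lem:Q}
There is a function $Q(\tau,\sigma,x)$, supported where $x\in\Omega_3$,
$t\geq h$ and $\omega\gtrsim1$, and with $\nu$-support in $\supp\zeta$, such
that for all $\sigma$ and $T$,
\begin{equation}\label{Q}
\int^T\big(\|qa-Q\|^2+[Q]^2\big)\,d\tau
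\lesssim e^{2T}\int^T\lambda^{-1}X^{1/8}B^2\,d\tau.
\end{equation}
\end{lem}

\begin{proof}
We fix $\sigma$ and use the coordinates $z$. The volume is $\Theta\,dz$, with
$\Theta\approx1$ and $\partial_\tau\Theta=q\Theta$. For $\varphi(z)$
independent of $\tau$, equation \eqref{eq} gives
\[
\Big|\frac{d}{d\tau}\int a\overline\varphi\,\Theta\,dz\Big|
\lesssim B\,\big(\|\varphi\|+\hbar^{1/2}\|\nabla\varphi\|\big).
\]
We integrate over $[\tau-\delta,\tau]$, $0<\delta\leq3$, with
$\varphi=a(\tau)-a(\tau-\delta)$. This gives
\[
\|\varphi\|^2\lesssim\big(B(\tau)+B(\tau-\delta)\big)
\Big(\int_{\tau-\delta}^\tau B\,d\tau'+\delta B(\tau-\delta)\Big).
\]
We also have $\|a\|^2\leq\jp\sigma^{-1}B^2$. Hence, on an interval $J$ of
length between $1$ and $3$,
\[
\int_{J\cap(J+\delta)}\|a(\tau)-a(\tau-\delta)\|^2\,d\tau
\lesssim\min(\delta,\jp\sigma^{-1})\int_JB^2\,d\tau.
\]
Integration against $\delta^{-15/8}d\delta$ yields
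\begin{equation}\label{Hs}
\|a\|^2_{H^{7/16}(J;L^2_z)}\lesssim\jp\sigma^{-1/8}\int_JB^2\,d\tau.
\end{equation}

Let $\theta_j(\tau)=\theta_0(\tau-j)$, $j\in\mathbb Z$, be a smooth partition
of unity with $\supp\theta_0\subset[-1,1]$. Put $\delta_j=1/\omega|_{\tau=j}$,
and define
\[
Q(\tau)=\sum_{j:\,\delta_j\leq1}\frac1{\delta_j}
\int_{\tau-\delta_j}^\tau\theta_jqa\,d\tau'.
\]
For $\tau\leq T$ we may replace $\theta_jqa$ here by
$f_j=1_{\tau\leq T}\theta_jqa$.

Characteristic functions of half-lines are multipliers on $H^s(\R)$ for
$0\leq s<1/2$ (see \cite{St}), and hence so are functions of bounded variation.
By \eqref{ray2},
\[
\|f_j\|_{H^{7/16}(\R;L^2_z)}\lesssim e^T\|a\|_{H^{7/16}(J_j;L^2_z)},
\qquad J_j=[j-2,\min(j+1,T)],
\]
for $j\leq T+1$. If $\delta_j\leq1$, then $\lambda\approx\delta_j^{-1}$ for
$|\tau-j|\leq2$. By Plancherel's theorem in $\tau$, the $j$-th term then
contributes $O(\delta_j^{7/8}\|f_j\|^2_{H^{7/16}})$ to the integral of
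$\|qa-Q\|^2+\lambda^{-2}\|DQ\|^2$. By \eqref{Hs}, these contributions sum to at
most the right side of \eqref{Q}. If $\delta_j>1$, then $\lambda\approx1$ there,
and $\|qa\|\lesssim tB$ suffices. The latter bound also handles
$\lambda^{-1}\|Q\|^2$. Finally, by Lemma \ref{Lem:weight},
\[
\int^T\lambda^{-2}\|\Gamma^{1/2}Q\|^2d\tau
\lesssim\int\sup_{\tau\leq T}|Q/\lambda|^2\,dz
\lesssim\int^T\lambda^{-2}(\|Q\|^2+\|DQ\|^2)\,d\tau.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:amp}]
If $Db+\frac12\hbar L\partial_\sigma b=e$ and $w(\tau,\sigma,x)$ is a real
weight, integration by parts over $\R_\sigma\times M$ gives
\begin{equation}\label{energy}
\begin{aligned}
\frac{d}{d\tau}\iint w|b|^2=\iint\Big(&(Dw+qw)|b|^2
+\tfrac12\hbar\,\partial_\sigma w\,|\nabla b|^2\\
&-\hbar\re(\overline b\,\nabla w\cdot\nabla\partial_\sigma b)
+2w\re(\overline be)\Big).
\end{aligned}
\end{equation}
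Let $\beta=\frac1{16}-t^{1/4}$, which lies in $[\frac1{32},\frac1{16}]$ when
$t_0$ is small. We set
\begin{gather*}
Z(\tau)=\int\jp\sigma^{1+\beta}\|a\|^2d\sigma,\qquad
N(\tau)=\hbar\int\jp\sigma^\beta\|\nabla a\|^2d\sigma,\\
E(\tau)=\sum_k\omega\lambda^\beta\int\|(1-R)a\|^2d\sigma.
\end{gather*}
These functions are bounded for each fixed $h$, because $a$ is smooth and
compactly supported in $(\nu,x)$. It suffices to prove that
$Z^*=\sup Z\lesssim1$.

\smallskip
\emph{Step 1: the weight in $\sigma$.}
Apply \eqref{energy} to $a$ with $w=\jp\sigma^{1+\beta}$. The terms with $q$
cancel and $Dw\leq0$. By \eqref{F},
\begin{equation}\label{Z}
Z'\leq C(N+\hbar),\qquad Z(\log h)=0.
\end{equation}
For $\xi\geq0$ and $0<\epsilon\leq1$ we have
$\xi\jp\sigma^\beta\leq\epsilon\jp\sigma^{1+\beta}
+\epsilon^{-\beta}\xi^{1+\beta}$. We use this with $\xi=\hbar L$. On the part
of the spectrum where $L\geq1$, the power $\xi^{1+\beta}$ is controlled by the
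term of $E$ with $k^2\approx L$. On the rest it is at most $\hbar$. Thus
\begin{equation}\label{N}
N\lesssim\epsilon Z+\epsilon^{-1/16}(E+\hbar).
\end{equation}

\smallskip
\emph{Step 2: a normal form.}
Fix $k$, and put
\[
c=-\omega^{-1}R\,\partial_\sigma^{-1}Q,\qquad b=(1-R)a-c.
\]
Since $\hbar L\partial_\sigma c=-(1-R)Q$, we have
$Db+\frac12\hbar L\partial_\sigma b=e$ with
\[
e=(1-R)F-\tfrac12(1-R)(qa-Q)-[D,R]a-Dc.
\]
We collect the remainders in
\begin{align*}
\mathcal R={}&\lambda^{-1/2}\big(t^{1/2}B+\|F\|+\|\nabla F\|\big)+k^{-2}\|a\|\\
&+\|qa-Q\|+[Q]+[\partial_\sigma^{-1}Q].
\end{align*}
On the support of $Q$ we have $\omega\approx\lambda$. So Lemmas \ref{Lem:comm}
and \ref{Lem:weight}, together with \eqref{half}, give
\begin{equation}\label{e}
\lambda^{1/2}\|c\|+\|\rho c\|+\|Dc\|\lesssim\mathcal R,\qquad
\|e\|\lesssim\|\rho b\|+\mathcal R.
\end{equation}
Moreover,
$\|\nabla\partial_\sigma b\|\lesssim\hbar^{-1/2}B+k\lambda^{-1}\|Q\|$. With the
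bound for $\nabla W$ and the Davies--Gaffney estimate, this yields
\begin{equation}\label{far}
\hbar\|\nabla W\|_{L^\infty}\|\nabla\partial_\sigma b\|
+\|b\|_{L^2(M\setminus\Omega_4)}\lesssim\mathcal R.
\end{equation}

\smallskip
\emph{Step 3: the gain from the motion in $\sigma$.}
Let $\Xi(0)=0$ and $\Xi'(s)=|s|^{-3/4}1_{|s|\leq1}$. Then $|\Xi|\leq4$ and
$|s\Xi'(s)|\leq1$. We apply \eqref{energy} to $b$ with
\[
w=\mu W\Big(1-\frac{\Xi(\sigma/\omega)}{100}\Big),\qquad
\mu=t^{1/2}\omega\lambda^\beta.
\]
Here $w\approx\mu$, and
\[
\frac{Dw}{w}\leq-\frac14-\frac14t^{1/4}\log\lambda-t^{-1/2}\Gamma,\qquad
-\hbar\,\partial_\sigma w\approx\mu k^{-2}\Xi'(\sigma/\omega).
\]
The corresponding terms of \eqref{energy} therefore control $\mu\mathcal D$,
where
\[
\mathcal D=(1+t^{1/4}\log\lambda)\|b\|^2+t^{-1/2}\|\Gamma^{1/2}b\|^2
+\Xi'(\sigma/\omega)k^{-2}\|\nabla b\|^2.
\]
By Lemma \ref{Lem:weight}, $\|\rho b\|\|b\|\lesssim t^{1/4}\mathcal D$. So for
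small $t_0$ we can absorb this term, as well as the part of $qw|b|^2$ in
$\Omega_4$. Using \eqref{e}, \eqref{far} and $b(\log h)=0$, we arrive at
\begin{equation}\label{D}
\int^T\!\!\int\mu\mathcal D\,d\sigma d\tau
\lesssim\int^T\!\!\int\mu\|b\|\mathcal R\,d\sigma d\tau.
\end{equation}

We claim that
\begin{equation}\label{flux}
X^{1/4}\|b\|^2\lesssim\mathcal D+X^{-1/4}(\lambda^{-1}B^2+\mathcal R^2).
\end{equation}
This is clear if $|\sigma|>\omega$, since then $X\leq2$. If $|\sigma|\leq\omega$,
then $X^{3/4}\lesssim\Xi'(\sigma/\omega)$. From
$\|b\|^2=k^{-2}(\nabla b,\nabla Ra)-(b,c)$ and \eqref{half} we get
\[
X^{1/4}\|b\|^2\lesssim X^{3/4}k^{-2}\|\nabla b\|^2
+X^{-1/4}\lambda^{-1}B^2+X^{1/4}\|c\|^2.
\]
Since $X^{1/4}\|c\|^2\lesssim X^{-1/4}\mathcal R^2$ by \eqref{e}, the claim
follows.

Now insert
$\|b\|\mathcal R\leq\epsilon X^{1/4}\|b\|^2+\epsilon^{-1}X^{-1/4}\mathcal R^2$
and \eqref{flux} into \eqref{D}. For every $\epsilon\leq\epsilon_0(n)$ we
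obtain
\begin{equation}\label{key}
\begin{aligned}
\int^T\!\!\int&\mu\|(1-R)a\|^2d\sigma d\tau\\
&\lesssim\int^T\!\!\int\mu X^{-1/4}
\big(\epsilon\lambda^{-1}B^2+\epsilon^{-1}\mathcal R^2\big)\,d\sigma d\tau.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 4: summation over $k$.}
The operator $\partial_\sigma^{-1}$ is bounded on $L^2(X^{-1/4}d\sigma)$, so we
may drop $[\partial_\sigma^{-1}Q]$ from $\mathcal R$ in \eqref{key}. The weight
$\mu X^{-1/4}$ decreases in $\tau$. Since \eqref{Q} holds for every upper
limit, it remains true with this weight on both sides. As
$\frac1{32}\leq\beta\leq\frac1{16}$, we also have
\[
\sum_k\omega\lambda^{\beta-1}X^{-1/8}\lesssim\jp\sigma^\beta,\qquad
\sum_k\omega\lambda^\beta k^{-4}\lesssim\hbar.
\]
Finally, $\int\jp\sigma^\beta B^2d\sigma\lesssim Z+N+\hbar\lesssim Z+E+\hbar$ by
\eqref{F} and \eqref{N}. Summing \eqref{key} over $k$, and using
$\int^Te^{\tau/2}\hbar\,d\tau\leq2h^{1/2}$, we get
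\begin{equation}\label{E}
\int^Te^{\tau/2}E\,d\tau\lesssim
\Big(\epsilon+\frac{e^T}{\epsilon}\Big)\int^Te^{\tau/2}(Z+E)\,d\tau
+\frac{h^{1/2}}{\epsilon}.
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
We may suppose that $Z^*$ exceeds a large constant, since otherwise there is
nothing to prove. For $\log h\leq T\leq\log t_0$ choose
\[
\epsilon^2=e^T+(he^{-T})^{1/2}/Z^*.
\]
This is small, so the term with $E$ on the right of \eqref{E} can be absorbed.
We find $\int_{T-1}^TE\,d\tau\lesssim\epsilon Z^*$. Then \eqref{N}, with the
same $\epsilon$, gives
\[
\int_{T-1}^TN\,d\tau\lesssim\epsilon^{15/16}Z^*.
\]
We sum over $T=\log t_0-j\geq\log h$, $j=0,1,\dots$. Both resulting series are
geometric, and \eqref{Z} yields
\[
Z^*\lesssim1+t_0^{15/32}Z^*+(Z^*)^{17/32}.
\]
For $t_0=t_0(n)$ small this implies $Z^*\lesssim1$. At $t=t_0$ we have
$\theta\chi=1$ on $B(o,2t_0)$ and $(1+\beta)/2\geq33/64$. This proves Theorem
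\ref{Th:amp}, and with it Theorems \ref{Th:cone} and \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave
equations in two space dimensions I}, Invent. Math. \textbf{145} (2001),
597--618.

\bibitem{AC} M. T. Anderson and J. Cheeger, \emph{$C^\alpha$-compactness for
manifolds with Ricci curvature and injectivity radius bounded below},
J. Differential Geom. \textbf{35} (1992), 265--281.

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport
relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des
fluides}, Arch. Rational Mech. Anal. \textbf{127} (1994), 159--181.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry
of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982),
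15--53.

\bibitem{CS} Y. Chen and H. F. Smith, \emph{Dispersive estimates for the wave
equation on Riemannian manifolds of bounded curvature}, Pure Appl. Anal.
\textbf{1} (2019), 101--148.

\bibitem{DW} X. Dai and G. Wei, \emph{A comparison-estimate of Toponogov type
for Ricci curvature}, Math. Ann. \textbf{303} (1995), 297--306.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several
variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem{FP} D. Frey and P. Portal, \emph{$L^p$ estimates for wave equations
with specific $C^{0,1}$ coefficients}, arXiv:2010.08326.

\bibitem{Go} D. Goldberg, \emph{A local version of real Hardy spaces}, Duke
Math. J. \textbf{46} (1979), 27--42.

\bibitem{HR} A. Hassell and J. Rozendaal, \emph{$L^p$ and $\mathcal H^p_{FIO}$
regularity for wave equations with rough coefficients}, Pure Appl. Anal.
\textbf{5} (2023); arXiv:2010.13761.

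\bibitem{LRS} N. Liu, J. Rozendaal and L. Song, \emph{$\mathcal H^1$ and bmo
regularity for wave equations with rough coefficients}, arXiv:2502.02511.

\bibitem{LRSY} N. Liu, J. Rozendaal, L. Song and L. Yan, \emph{Local smoothing
and Hardy spaces for Fourier integral operators on manifolds},
arXiv:2211.10521.

\bibitem{MV} S. Meda and G. Veronelli, \emph{Local Riesz transform and local
Hardy spaces on Riemannian manifolds with bounded geometry}, arXiv:2008.11460.

\bibitem{Mi} A. Miyachi, \emph{On some estimates for the wave equation in $L^p$
and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980),
331--354.

\bibitem{Pe} J. C. Peral, \emph{$L^p$ estimates for the wave equation},
J. Funct. Anal. \textbf{36} (1980), 114--145.

\bibitem{RS} M. Ruzhansky and M. Sugimoto, \emph{A local-to-global boundedness
argument and Fourier integral operators}, J. Math. Anal. Appl. \textbf{473}
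(2019), 892--904.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity
properties of Fourier integral operators}, Ann. of Math. (2) \textbf{134}
(1991), 231--251.

\bibitem{St} R. S. Strichartz, \emph{Multipliers on fractional Sobolev spaces},
J. Math. Mech. \textbf{16} (1967), 1031--1060.

\end{thebibliography}

\end{document}
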